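\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tA}{{\tilde A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{Yang-Mills connections which concentrate along closed geodesics for an open set of metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq5$, and consider solutions $A_k$ of the Yang-Mills equations
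\[D_A^*F_A=0\]
with bounded energy $\int_M|F_{A_k}|^2$. By the work of G. Tian \cite{Ti}, energy can be lost only along a rectifiable set of codimension four, which is minimal under a suitable hypothesis on the limit. The converse problem is to find, for a given metric, a sequence which does blow up along a given minimal submanifold.

S. Brendle \cite{Br} reduced this problem to a balancing condition for the centre, scale and framing of an instanton in each normal space. For a closed geodesic $\gamma$ in a five-manifold and a parallel framing, the leading part of the equation for the scale is
\begin{equation}\label{linear}
\lambda''+\tfrac14\Ric(\gamma',\gamma')\,\lambda=0.
\end{equation}
This equation is linear, so it has a positive solution only if an eigenvalue happens to vanish. Even then, a finite-dimensional obstruction remains in \cite[Section 8]{Br}. The examples of blow-up on closed manifolds known to us rely on symmetry or on a special geometric structure. All this suggests that blow-up along a smooth submanifold should disappear when the metric is perturbed.

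We show that in dimension five it does not. From now on, $M$ is a closed connected oriented five-manifold with $H^1(M,\R)=0$, and all metrics are smooth. We use the norm $|\eta|^2=-\tr\eta^2$, for which an instanton of charge one has energy $8\pi^2$. We say that a simple closed geodesic $\gamma$ \emph{is a blow-up set for $g$} if the trivial $SU(4)$-bundle carries smooth connections $A_k$, all Yang-Mills for the same metric $g$, such that
\[|F_{A_k}|^2\,dvol\rightharpoonup16\pi^2\,dH^1|_\gamma\]
and $|F_{A_k}|\to0$ locally uniformly on $M\setminus\gamma$.

\begin{theorem}\label{open}
There is a set of metrics on $M$, open in the $C^2$ topology and dense in the $C^1$ topology, such that for every $g$ in this set some closed geodesic is a blow-up set for $g$.
\end{theorem}

\begin{theorem}\label{sphere}
The round metric on the unit sphere $S^5$ has a $C^2$-neighborhood with the following property. For all $g$ in a $C^2$-open and $C^\infty$-dense subset of it, every closed geodesic of length less than $3\pi$ is a blow-up set for $g$.
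\end{theorem}

In particular, no genericity assumption on the metric can make the space of Yang-Mills connections of bounded energy compact, or finite, modulo gauge. Products give examples in all dimensions $n\geq5$, but we claim openness only for $n=5$.

The construction is as follows. In each normal space of $\gamma$ we place the direct sum of an instanton and an anti-instanton. Such a pair $q$ has centres $v_\pm$, scales $\lambda_\pm$ and a framing. The pairs with nearly equal centres and scales form a manifold $\cC$, which carries the $L^2$ metric and an action of $SU(4)\times SO(4)$. Let $\cC^0\subset\cC$ consist of the pairs with block diagonal framing. Each pair is an unstable Yang-Mills connection on $\R^4$, and its linearized operator has a single negative eigenvalue $-\omega(q)^2$. After the pair is shrunk by a factor $\varepsilon$, the corresponding mode oscillates along $\gamma$ with frequency $\omega/\varepsilon$. We excite this mode with amplitude of order $\varepsilon$. On average it exerts a force on $q$ of the same order as the curvature of $M$.

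By a \emph{loop along $\gamma$} we mean a section of the bundle with fibre $\cC$ associated with the normal bundle $N\gamma$. Let $x\in\R/\ell\mathbb Z$ be arc length, let $R_x(v,v)=\langle R(v,\gamma')\gamma',v\rangle$, and put
\[P_x(q)=2\pi^2\sum_\pm\Big(R_x(v_\pm,v_\pm)+\tfrac12\Ric(\gamma',\gamma')\,\lambda_\pm^2\Big).\]
A loop is \emph{balanced} if
\begin{equation}\label{balance}
\nabla_xq'+\nabla P_x(q)+\nabla\omega(q)=0,
\end{equation}
that is, if it is a critical point of the action $\int(\frac12|q'|^2-P_x-\omega)\,dx$. It is \emph{non-degenerate} if the kernel of the linearization $\cJ$ of (\ref{balance}) is the tangent space of its $SU(4)$-orbit. For trivial holonomy, constant framing, $v_\pm=0$ and $\lambda_\pm=\lambda$, equation (\ref{balance}) becomes
\[\lambda''+\tfrac14\Ric(\gamma',\gamma')\,\lambda=c_*\lambda^{-2}\]
with a universal constant $c_*>0$. Unlike (\ref{linear}), this equation has non-degenerate solutions. Both theorems follow from the next one.

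\begin{theorem}\label{glue}
If a simple closed geodesic $\gamma$ of $(M,g)$ carries a non-degenerate balanced loop $q_0$ with values in $\cC^0$, then $\gamma$ is a blow-up set for $g$.
\end{theorem}

In Sections 2 and 3, we study the linearized operator on $\R^4$ and on $\R\times\R^4$. In Section 4, we define the approximate solutions. In Sections 5 and 6, we solve the Yang-Mills equations modulo the zero modes and the unstable mode of each normal space.

In Section 7, we solve the remaining equations. The integer $k$ is the number of oscillations along $\gamma$. The waves travelling in the two directions are in resonance, and we select a combination of them by the Lefschetz fixed point theorem. This leaves fifteen real obstructions, which vanish by gauge invariance. In Section 8, we estimate the Hessian of $\omega$ and deduce Theorems \ref{open} and \ref{sphere}.

The reduction in Sections 4--6 follows the scheme of \cite{Br}; see also F. Pacard and M. Ritor\'e \cite{PR}. T. Walpuski \cite{Wa1,Wa2} glued instantons along calibrated submanifolds of $G_2$- and $Spin(7)$-manifolds. In gauge theories with a Higgs field the scale of the model solution is fixed, and concentration along non-degenerate minimal submanifolds was obtained by G. De Philippis and A. Pigati \cite{DP} and by M. Badran \cite{Ba}, among others. Badran also uses gauge invariance to remove a final obstruction.

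The fact that a fast oscillation acts through a potential proportional to its frequency is classical in mechanics \cite{RU,Ta}. The closest geometric analogue of our solutions are the Delaunay surfaces along closed geodesics constructed by S. Ma \cite{Ma}, following R. Mazzeo and F. Pacard \cite{MP}. A singular periodic equation for the scale of a bubble also appears in \cite{DPV}, where it comes from a perturbation of the exponent in the equation.

\section{The linearized operator on $\R^4$}

We identify $\R^4$ with $\mathbb H$ and $\mathfrak{su}(2)$ with $\operatorname{Im}\mathbb H$. Let $b_\pm(v,\lambda)$ be the translates by $v$ of
\[\frac{\lambda^2}{\lambda^2+|y|^2}\,\frac{\operatorname{Im}(\bar y\,dy)}{|y|^2},\qquad
\frac{\lambda^2}{\lambda^2+|y|^2}\,\frac{\operatorname{Im}(y\,d\bar y)}{|y|^2}.\]
These are the basic instantons of the two opposite dualities, in the gauge which is regular at infinity. They satisfy $d^*b_\pm=0$ and $|F|^2=48\lambda^4(\lambda^2+|y-v|^2)^{-4}$.

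Let $G=SU(4)$, $h=\diag(i,i,-i,-i)$ and $H=\exp(\R h)$. Let $\cC$ be the $24$-dimensional manifold of all $q=(v_+,v_-,\lambda_+,\lambda_-,uH)$ with $uH\in G/H$ and
\[|v_+-v_-|+|\lambda_+-\lambda_-|<c_0\lambda_+,\]
where $c_0>0$ is a small constant. The submanifold $\cC^0$ is given by $u=\diag(u_+,u_-)$ with $u_\pm\in SU(2)$. It is a component of the fixed point set of $H$. Put
\[B=B_q=u\,\diag\big(b_+(v_+,\lambda_+),b_-(v_-,\lambda_-)\big)\,u^{-1}.\]
The singularities at $v_\pm$ are removable, so $B$ is a smooth Yang-Mills connection on a bundle $E_+\oplus E_-$ over $\R^4$. The group $G$ acts on $\cC$ by constant gauge transformations. The rotation $y\mapsto p_1yp_2^{-1}$ acts by rotating $v_\pm$ and replacing $u$ by $u\diag(p_2^{-1},p_1^{-1})$.

Let $\rho=1+|y|$. In this section, decay estimates are locally uniform in $q$. They persist under derivatives in $q$, and improve by one power under each derivative in $y$.

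Locally in $q$, we identify the bundles by isomorphisms which equal the identity for large $|y|$. For $\xi\in T_q\cC$ we have $\partial_\xi B=O(\rho^{-3})$ and $D_B^*\partial_\xi B=O(\rho^{-6})$. By Kato's inequality and the maximum principle, there is a unique $\Phi(\xi)=O(\rho^{-2})$ such that
\[Z(\xi)=\partial_\xi B-D_B\Phi(\xi)=O(\rho^{-3})\]
satisfies $D_B^*Z(\xi)=0$. The connection $\mathbb B=B+\Phi$ over $\cC\times\R^4$ does not depend on the identifications. It is invariant under $G\times SO(4)$, and its mixed curvature is $Z$.

The map $Z$ is injective. Indeed, if $Z(\xi)=0$, then $\xi$ preserves the functions $|F_B^\pm|^2$, hence the centres and scales. So $\xi$ is the vector $\eta^\sharp$ generated by some $\eta\in\mathfrak{su}(4)$. Now
\begin{equation}\label{framing}
Z(\eta^\sharp)=-D_B\hat\eta
\end{equation}
for a smooth section $\hat\eta=\eta+O(\rho^{-2})$. If $\hat\eta$ is parallel, then $\eta\in\R\,uhu^{-1}$ and $\eta^\sharp=0$. We give $\cC$ the metric $|\xi|=\|Z(\xi)\|_{L^2}$.

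\begin{lemma}\label{metric}
The Levi-Civita connection of $\cC$ is given by
\[\langle\nabla_{\xi_1}\xi_2,\xi_3\rangle=\langle D_{\mathbb B,\xi_1}Z(\xi_2),Z(\xi_3)\rangle_{L^2}.\]
The submanifold $\cC^0$ is totally geodesic, and its metric is
\[\sum_\pm\big(4\pi^2|dv_\pm|^2+8\pi^2|d(\lambda_\pm u_\pm)|^2\big).\]
\end{lemma}

\begin{proof}
The first formula defines a metric connection. By the Bianchi identity, its torsion is the projection of $-D_B(F_{\mathbb B}(\xi_1,\xi_2))$. This vanishes because $F_{\mathbb B}(\xi_1,\xi_2)=O(\rho^{-2})$ and $Z$ is coclosed.

A component of the fixed point set of a group of isometries is totally geodesic. Along $\cC^0$, each block of $Z$ has the form $F(X,\cdot)$, where $X$ is a combination of a translation, the dilation about the centre, and a rotation about the centre of duality opposite to $F$ (see \cite[Section 2]{Br}). The second formula follows from $|F(X,\cdot)|^2=\frac12|X|^2|F|^2$ and
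\begin{equation}\label{moments}
\int y_\alpha y_\beta\,|F|^2\,dy=8\pi^2\big(v_\alpha v_\beta+\tfrac12\lambda^2\delta_{\alpha\beta}\big).\qedhere
\end{equation}
\end{proof}

For any connection $A$, let $L_A$ be the linearization of $A\mapsto D_A^*F_A$, and let $\LL_A=L_A+D_AD_A^*$. The Weitzenb\"ock formula \cite{BL} reads
\begin{equation}\label{weitz}
\LL_Aa=\nabla_A^*\nabla_Aa+a\circ\Ric+2\sum_j[F_A(e_j,\cdot),a(e_j)].
\end{equation}
Let $\dot H^1$ be the completion of the compactly supported $1$-forms on $\R^4$ in the norm $\|\nabla_Ba\|_{L^2}$.

\begin{proposition}\label{spectrum}
If $c_0$ is small, the kernel of $\LL_B$ in $\dot H^1$ is $Z(T_q\cC)$. Moreover, $\LL_B$ has exactly one negative eigenvalue $-\omega(q)^2$ on $L^2$. Its eigenspace $\cN_q$ is a complex line of $1$-forms with values in the off-diagonal block $\operatorname{Hom}(E_-,E_+)$.
\end{proposition}

\begin{proof}
First let $v_\pm=0$, $\lambda_\pm=1$ and $u=1$. Then $E_\pm$ are the spinor bundles of the round $S^4$. Consider the operator (\ref{weitz}) for the round metric. It preserves the splitting of the adjoint bundle into
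\[\mathfrak{su}(E_+)\oplus\mathfrak{su}(E_-)\oplus\R h\oplus\operatorname{Hom}(E_-,E_+).\]
On each of the first two summands it is non-negative with a kernel of dimension $5$ \cite{AHS}. On the third it is the Hodge Laplacian, which is positive. The fourth summand is $TS^4\otimes\C$ with the Levi-Civita connection. If we regard $a$ as an endomorphism of this bundle, the operator is
\[\nabla^*\nabla a+3a+2\big(a^T-(\tr a)\,\mathrm{Id}\big).\]
On multiples of the identity, skew tensors and trace-free symmetric tensors it equals $\nabla^*\nabla-3$, $\nabla^*\nabla+1$ and $\nabla^*\nabla+5$, respectively. The first positive eigenvalue of the Laplacian of $S^4$ is $4$. So this block has no kernel and has complex index one.

On both $S^4$ and $\R^4$, the index of $\LL_B$ in each block equals that of the second variation of the energy, as one sees by projecting to coclosed forms. The second variation is conformally invariant, and a point has zero capacity. This proves the statement about the negative spectrum.

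Suppose that $a\in\dot H^1$ and $\LL_Ba=0$. Elliptic estimates give $a=O(\rho^{-1})$, hence $\Delta a=O(\rho^{-5})$ near infinity, hence $a=O(\rho^{-2})$. Since $D_B^*L_B=0$, the section $D_B^*a$ is harmonic and decays, so it vanishes. Thus $a$ is a bounded $W^{1,2}$ solution of $L_Ba=0$ on $S^4$. Write $a=a_1+D_BU$, where $a_1$ is in the $10$-dimensional kernel found above and $U$ is Lipschitz. If $a_1=0$ and $U(\infty)\in\R h$, then $U-U(\infty)$ is harmonic on $\R^4$ and decays, so $a=0$. The kernel therefore has dimension at most $10+14=24$.

The quadratic forms of $\LL_B$ on $\dot H^1$ are Fredholm and depend continuously on $q$, and their kernels always contain $Z(T_q\cC)$. Hence nullity and index are constant near the pair just considered. Translations, dilations and the action of $G$ give the general case.
\end{proof}

The function $\omega>0$ and the line bundle $\cN$ are smooth, and $\omega$ is homogeneous of degree $-1$ under dilations. The elements of $\cN_q$ decay exponentially, as do their derivatives in $y$ and $q$. They are coclosed, since $D_B^*\LL_B=D_B^*D_BD_B^*$. We put
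\[\cV_q=Z(T_q\cC)\oplus\cN_q\subset L^2.\]

\begin{lemma}\label{force}
Let $Q_B(a)$ be the quadratic part of $D_{B+a}^*F_{B+a}$. For $a\in\cN_q$, the orthogonal projection of $Q_B(a)$ to $\cV_q$ is $-\omega\,\|a\|_{L^2}^2\,Z(\nabla\omega)$.
\end{lemma}

\begin{proof}
The form $Q_B(a)$ is block diagonal, so it is orthogonal to $\cN_q$. By the symmetry of the third variation of the energy, $2\langle Q_B(a),Z(\xi)\rangle$ is the derivative of $\langle L_Ba,a\rangle$ when $B$ moves with velocity $Z(\xi)$. We may replace $L_B$ by $\LL_B$, because $D_B^*a=0$. By first order perturbation theory, this derivative is $-\partial_\xi(\omega^2)\|a\|_{L^2}^2$.
\end{proof}

\section{The model problem on $\R\times\R^4$}

Fix $\nu=\frac1{10}$. We pull $B_q$ back to $\R\times\R^4$, with coordinates $(s,y)$. Greek indices refer to the vertical variables $y$.

\begin{proposition}\label{liouville}
Let $b$ be a $1$-form on $\R\times\R^4$ with $\LL_Bb=0$ and $|b|\leq\rho^{-1-\nu}$. If the vertical part of $b(s,\cdot)$ is orthogonal to $\cV_q$ for every $s$, then $b=0$.
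\end{proposition}

\begin{proof}
The operator has the form $-\partial_s^2+\LL'$. Here $\LL'$ acts on the vertical part as the operator of Section 2, and on the coefficient of $ds$ as $D_B^*D_B$. By interior estimates, $c=\partial_sb$ satisfies $|\nabla^jc|\leq C\rho^{-2-\nu-j}$. So $\|c(s,\cdot)\|_{L^2}$ is bounded. Since $c(s,\cdot)$ is orthogonal to $\cN_q$,
\[\tfrac12\partial_s^2\|c\|_{L^2}^2=\|\partial_sc\|_{L^2}^2+\langle\LL'c,c\rangle\geq\|\partial_sc\|_{L^2}^2.\]
A bounded convex function on $\R$ is constant, so $\partial_s^2b=0$. As $b$ is bounded, it does not depend on $s$. Its vertical part vanishes by Proposition \ref{spectrum}, and the coefficient of $ds$ vanishes by the maximum principle.
\end{proof}

\section{The approximate solutions}

Let $\gamma$ and $q_0$ be as in Theorem \ref{glue}. Until the end of Section 7 we work with the metric $\varepsilon^{-2}g$, and we put $\rho=1+\dist(\cdot,\gamma)\leq C/\varepsilon$. Let $(s,y)$, with $s=x/\varepsilon$, be Fermi coordinates with respect to a local parallel frame of $N\gamma$. All our definitions are independent of this frame. The coefficients of the metric are
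\begin{equation}\label{fermi}
\begin{aligned}
g_{ss}&=1-\varepsilon^2R_x(y,y)+O(\varepsilon^3\rho^3),\qquad g_{s\alpha}=O(\varepsilon^2\rho^2),\\
g_{\alpha\beta}&=\delta_{\alpha\beta}+\varepsilon^2g^{(2)}_{\alpha\beta}(x,y)+O(\varepsilon^3\rho^3),
\end{aligned}
\end{equation}
where $g^{(2)}$ is quadratic in $y$. A prime denotes the derivative in $x$. Let $\chi$ be a fixed cut-off function of $\varepsilon|y|$, equal to $1$ near $\gamma$ and supported in a tubular neighborhood.

The \emph{glueing data} consist of a loop $q=\exp_{q_0}\xi$ and a complex function $\varphi$ on $\gamma$, both of class $W^{2,\infty}$, such that
\begin{equation}\label{data}
|\xi|+|\xi'|\leq K\varepsilon^{2/5},\qquad|\xi''|\leq K,\qquad|\varphi|+|\varphi_s|+|\varphi_{ss}|\leq K\varepsilon.
\end{equation}
Constants may depend on $K$ unless we say otherwise, and $\varepsilon$ is small in terms of $K$.

We pull back $\mathbb B$ by the map $(s,y)\mapsto(q(\varepsilon s),y)$, multiply the connection form by $\chi$ in the trivialization at infinity, and extend by the trivial connection. This defines a connection $A$ over $M$. Let $A_0$ be the connection obtained from $q_0$ in this way. It preserves a splitting $E_+\oplus E_-$, so $h$ is a global $A_0$-parallel section. The classes $c_2(E_\pm)$ are the Poincar\'e duals of $\gamma$ with its two orientations. Since $SU(4)$-bundles over a five-manifold are classified by $c_2$, the bundle $E_+\oplus E_-$ is trivial.

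We identify the bundle of each pair near $q_0(x)$ with that of $q_0(x)$, smoothly in $x$ and in the pair, by isomorphisms which equal the identity for $\rho\geq\rho_0$. Then $A$ is a Lipschitz connection on the bundle of $A_0$, and
\begin{equation}\label{close}
|A-A_0|\leq C\varepsilon^{2/5}\rho^{-3}.
\end{equation}

For a $1$-form $f$ on $M$, define $\Pi f(x)\in\cV_{q(x)}$ by
\[\langle\Pi f,V\rangle=\int_{\R^4}\chi\,|ds|^{-2}\sum_\alpha\langle f_\alpha,V_\alpha\rangle\,dy\qquad\text{for all }V\in\cV_{q(x)}.\]
For a section $V$ of $\cV$ along $q$, let $\tilde V$ be the $1$-form on $M$ such that
\begin{equation}\label{tilde}
\langle f,\tilde V\rangle\,dvol=\chi\sum_\alpha\langle f_\alpha,V_\alpha\rangle\,dy\,ds\qquad\text{for all }f.
\end{equation}
By (\ref{fermi}) we have $\tilde V=\chi V+O(\varepsilon^2\rho^2|V|)$ pointwise. Hence
\begin{equation}\label{gram}
\Pi\tilde V=\big(1+O(\varepsilon^2|\log\varepsilon|)\big)V.
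\end{equation}

Next we choose a frame of $\cN$. The projection of $D_{\mathbb B}$ is a unitary connection on $\cN$. Over $\cC^0$, the connection $\mathbb B$ has structure group $SU(2)\times SU(2)$, so $\operatorname{Hom}(E_-,E_+)$ has a parallel real structure. The space of centres and scales is contractible, and $-1$ acts trivially on this block. Hence $\cN|_{\cC^0}$ has a real unit section, which is necessarily parallel. Let $\Psi(x)\in\cN_{q(x)}$ be obtained from it by parallel transport along $\tau\mapsto\exp_{q_0(x)}\tau\xi(x)$. We claim that
\begin{equation}\label{berry}
\text{the projection of $D_x\Psi$ to $\cN$ is $O(\varepsilon^{4/5})$.}
\end{equation}
Up to sign, this projection is $F_\cN(\xi,q_0')\Psi+O(|\xi|^2+|\xi'|^2)$. The linear form $F_\cN(\cdot,q_0')$ vanishes on $T\cC^0$ by flatness, and on the normal space of $\cC^0$ by $H$-invariance. This gives (\ref{berry}).

Our approximate solution is $A+a_0$, where $a_0=\chi\,\varphi\,\Psi$.

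\begin{proposition}\label{error}
We have $|D_A^*F_A|\leq C\varepsilon^2\rho^{-3}$ and
\[\Pi(D_A^*F_A)=-\varepsilon^2Z(\nabla_xq'+\nabla P_x)+\varepsilon^2\,\Gamma\,\Psi+O(\varepsilon^3),\]
where $\Gamma$ is a smooth complex function of $(x,q,q')$.
\end{proposition}

\begin{proof}
Where $\chi=1$, we have $F_{\alpha\beta}=O(\rho^{-4})$ and $F_{s\alpha}=\varepsilon Z(q')_\alpha=O(\varepsilon\rho^{-3})$. Since $B$ is Yang-Mills and $Z$ is coclosed, the value of $D_A^*F_A$ for the Euclidean metric is the vertical form $-\varepsilon^2D_x(Z(q'))$. By Lemma \ref{metric}, its projection to $Z(T\cC)$ is $-\varepsilon^2Z(\nabla_xq')$. Its projection to $\cN$ does not involve $q''$.

Now insert (\ref{fermi}). Every new term which contains $F_{s\alpha}$, a derivative in $s$, or a cubic term of the metric is $O(\varepsilon^3\rho^{-2})$. So are the terms produced by $\chi$. These contribute $O(\varepsilon^3)$ to the projection. The other new terms are $O(\varepsilon^2\rho^{-3})$ and depend only on $x$, $q$ and $y$. Their vertical part is $\varepsilon^2$ times the $L^2$ gradient of the functional
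\[B\mapsto-\frac14\int R_x(y,y)\,|F_B|^2\,dy+\int\langle T_B,g^{(2)}\rangle\,dy,\]
where $T_B$ is a constant multiple of the stress-energy tensor. In dimension four, $T_B$ is a contraction of $F_B^+$ with $F_B^-$. It vanishes on $\cC$, because these two forms take values in orthogonal subalgebras. By (\ref{moments}), the functional equals $-P_x$ on $\cC$. It is gauge invariant, so its derivative in the direction $Z(\xi_1)$ is $-dP_x(\xi_1)$. Finally, the weight $\chi|ds|^{-2}$ changes these projections by $O(\varepsilon^4|\log\varepsilon|)$.
\end{proof}

\begin{proposition}\label{wave}
We have $\LL_Aa_0=-(\varphi_{ss}+\omega^2\varphi)\tilde\Psi+O(\varepsilon^2e^{-c\rho})$ for some $c>0$, and
\[\Pi\LL_Aa_0=-(\varphi_{ss}+\omega^2\varphi)\Psi+\varepsilon^2Z(\Lambda\varphi')+O(\varepsilon^{14/5}),\]
where $\Lambda:\C\to T_q\cC$ is real linear and depends smoothly on $(x,q,q')$.
\end{proposition}

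\begin{proof}
By (\ref{weitz}) and (\ref{fermi}), the coefficient of $ds$ in $\LL_Aa_0$ is $O(\varepsilon^2e^{-c\rho})$. The vertical part is
\[-(\varphi_{ss}+\omega^2\varphi)\Psi-2\varepsilon\big(\operatorname{Re}\varphi_s\,D_x\Psi+\operatorname{Im}\varphi_s\,D_x(i\Psi)\big)+O(\varepsilon^3e^{-c\rho}).\]
Now use $\varphi_s=\varepsilon\varphi'$ and (\ref{berry}).
\end{proof}

\section{Weighted estimates for the linearized operator}

For $1$-forms on $M$, let
\[\|b\|_X=\sup\big(\rho^{1+\nu}|b|+\rho^{2+\nu}|\nabla_Ab|\big),\qquad\|f\|_Y=\operatorname{ess\,sup}\rho^{3+\nu}|f|.\]
We write $b\perp\cV$ if $\int\chi\sum_\alpha\langle b_\alpha,V_\alpha\rangle\,dy=0$ for every $x$ and every $V\in\cV_{q(x)}$. Fix $p>5$.

\begin{lemma}\label{commute}
If $b\in W^{1,2}$ and $b\perp\cV$, then the distribution $\Pi\LL_Ab$ is a function, and on almost every normal slice
\[|\Pi\LL_Ab|\leq C\varepsilon\int_{\operatorname{supp}\chi}\rho^{-3}\big(|b|+|\nabla_Ab|\big)\,dy.\]
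In particular, $|\Pi\LL_Ab|\leq C\varepsilon\|b\|_X$.
\end{lemma}

\begin{proof}
The vertical part of $|ds|^{-2}\LL_Ab$ is
\[-D_s^2b+\LL_Bb+O(\varepsilon^2\rho^2)\nabla_y\nabla b+O(\varepsilon)\nabla b+O(\varepsilon)b.\]
Here $\LL_B$ is the operator on the slice. The factor $|ds|^{-2}$ ensures that no error term contains two derivatives in $s$. The $y$-derivatives of the coefficient $O(\varepsilon^2\rho^2)$ are $O(\varepsilon)$.

We pair this expression with $\chi V$, where $V$ belongs to a smooth local frame of $\cV$, evaluated at $q(x)$. After one integration by parts in $y$, the last three terms satisfy the required bound. For the second term, we use $\LL_B(\chi V)=\chi\LL_BV+O(\varepsilon^2\rho^{-3})$ and $\LL_BV\in\cV_q$. For the first, we differentiate the condition $b\perp\cV$ twice:
\[-\int\chi\langle D_s^2b,V\rangle\,dy=\int\chi\big(2\langle D_sb,D_sV\rangle+\langle b,D_s^2V\rangle\big)\,dy.\]
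Since $D_sV=O(\varepsilon\rho^{-3})$ and $D_s^2V=O(\varepsilon^2\rho^{-3})$, the estimate follows.
\end{proof}

\begin{proposition}\label{apriori}
If $b\in W^{2,p}$ and $b\perp\cV$, then $\|b\|_X\leq C\|\LL_Ab\|_Y$.
\end{proposition}

\begin{proof}
By interior $W^{2,p}$ estimates on balls of radius comparable to $\rho$, it is enough to bound $\sup\rho^{1+\nu}|b|$. If there is no such bound, we find $\varepsilon_j\to0$, glueing data, and forms $b_j\perp\cV$ with $\|\LL_Ab_j\|_Y\to0$, such that $\rho^{1+\nu}|b_j|$ has maximum $1$ at a point $z_j$. We rescale lengths by $\rho(z_j)$ and normalize $b_j$ accordingly. A subsequence converges in $C^1_{loc}$ to a non-zero limit $b$, and one of three cases occurs.

(i) The numbers $\rho(z_j)$ are bounded. Then a multiple of $b$ contradicts Proposition \ref{liouville}. The orthogonality passes to the limit because $\rho^{-4-\nu}$ is integrable on $\R^4$.

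(ii) We have $\rho(z_j)\to\infty$ and $\varepsilon_j\rho(z_j)\to0$. The rescaled connections become trivial. So $b$ is harmonic on $\R\times(\R^4\setminus0)$, and $|b|\leq|y|^{-1-\nu}$. Since $1+\nu<2$, the axis is removable. The mean value property on large balls gives $b=0$.

(iii) The numbers $\varepsilon_j\rho(z_j)$ are bounded below. Then $b$ is a harmonic $1$-form on $M\setminus\gamma$, bounded by a multiple of $\dist(\cdot,\gamma)^{-1-\nu}$. It extends across $\gamma$, and it vanishes because $H^1(M,\R)=0$.
\end{proof}

\begin{proposition}\label{inverse}
For every bounded $f$ there is a unique pair $(b,V)$, with $b\in W^{2,p}$, $b\perp\cV$ and $V$ a bounded section of $\cV$, such that $\LL_Ab=f+\tilde V$. It satisfies $\|b\|_X\leq C\varepsilon^{-\nu}\|f\|_Y$.
\end{proposition}

\begin{proof}
For any solution, Lemma \ref{commute} and (\ref{gram}) give $\sup|V|\leq C(\|f\|_Y+\varepsilon\|b\|_X)$. Moreover, $\|\tilde V\|_Y\leq C\varepsilon^{-\nu}\sup|V|$. Proposition \ref{apriori} now yields the estimate, and hence uniqueness.

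For existence, consider the quadratic form of $\LL_A$ on the closed subspace $\{b\perp\cV\}$ of $W^{1,2}$. It satisfies G\aa rding's inequality, so the Fredholm alternative applies. A weak solution satisfies $\LL_Ab=f+\tilde V$ for some $V$ of class $W^{-1,2}$. By Lemma \ref{commute} and (\ref{gram}), $b\in W^{1,r}$ implies $V\in L^r$ for $2\leq r\leq\infty$. For $r<\infty$ this in turn implies $b\in W^{2,r}$. After finitely many steps we obtain $b\in W^{2,p}$ and $V\in L^\infty$. Weak solutions are therefore unique, and so they exist.
\end{proof}

\section{The nonlinear problem}

Fix a geodesic ball $\mathcal O$ of $(M,g)$ outside the support of $\chi$, and let $\av$ denote the mean value over $\mathcal O$. Let $\chi_1$ be a fixed function of $\rho$ which vanishes for $\rho\leq\rho_0$ and equals $1$ for $\rho\geq2\rho_0$. For $a=a_0+b$, we put
\[\tA=A+a,\qquad U=D_A^*a-\chi_1\av(D_A^*a).\]
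The second term in $U$ ensures that $\av U=0$, which we need in Proposition \ref{noether}.

\begin{proposition}\label{nonlinear}
For all glueing data there is a unique pair $(b,V)$ with $b\in W^{2,p}$, $b\perp\cV$, $\|b\|_X\leq\varepsilon^{3/2}$ and
\begin{equation}\label{projected}
D_\tA^*F_\tA+D_\tA U=\tilde V.
\end{equation}
It satisfies $\|b\|_X\leq C\varepsilon^{9/5}$. If we write $V=Z(V_1)+V_2\Psi$, then
\begin{align}
V_1&=-\varepsilon^2(\nabla_xq'+\nabla P_x-\Lambda\varphi')-\omega|\varphi|^2\nabla\omega+O(\varepsilon^{14/5}),\label{V1}\\
V_2&=-(\varphi_{ss}+\omega^2\varphi)+\varepsilon^2\Gamma+O(\varepsilon^{14/5}).\label{V2}
\end{align}
\end{proposition}

\begin{proof}
The left side of (\ref{projected}) equals
\[D_A^*F_A+\LL_Aa_0+\LL_Ab+Q(a_0+b)-S(b).\]
Here $Q(a)$ consists of terms of the form $a\cdot\nabla_Aa$ and $a\cdot a\cdot a$, and $S(b)=D_\tA(\chi_1\av(D_A^*b))$. We have $\|Q(a_0)\|_Y\leq C\varepsilon^2$. On the ball $\|b\|_X\leq\varepsilon^{3/2}$, the map $b\mapsto Q(a_0+b)$ has Lipschitz constant $O(\varepsilon)$ from $X$ to $Y$. The same holds for $S$, because $|\av(D_A^*b)|\leq C\varepsilon^{2+\nu}\|b\|_X$ and
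\[\|D_\tA(\chi_1\eta)\|_Y\leq C\big(\varepsilon^{-\nu}+\varepsilon^{-2}\|b\|_X\big)|\eta|\qquad\text{for }\eta\in\mathfrak{su}(4).\]
By Propositions \ref{error} and \ref{wave}, $D_A^*F_A+\LL_Aa_0$ has $Y$-norm $O(\varepsilon^{2-\nu})$, apart from a term which can be absorbed in $\tilde V$. Proposition \ref{inverse} and the contraction principle give a unique solution, and $\|b\|_X\leq C\varepsilon^{2-2\nu}=C\varepsilon^{9/5}$.

We now apply $\Pi$ to (\ref{projected}). By Lemma \ref{commute} and the Lipschitz bounds, all terms containing $b$ contribute $O(\varepsilon\|b\|_X)=O(\varepsilon^{14/5})$. Since $a_0$ is vertical and $\Psi$ is coclosed, the vertical part of $Q(a_0)$ is $Q_B(\varphi\Psi)+O(\varepsilon^3e^{-c\rho})$. The expansions follow from Lemma \ref{force}, Propositions \ref{error} and \ref{wave}, and (\ref{gram}).
\end{proof}

We record two consequences of uniqueness.

First, the construction commutes with constant gauge transformations in $H$. The element $\exp(th)$ fixes $q_0$, acts linearly on $\xi$, and multiplies $\varphi$ and $V_2$ by $e^{2it}$.

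Second, suppose that $\varepsilon_j\to\varepsilon>0$ and that glueing data $(\xi_j,\varphi_j)$ converge in $C^1$. Then the corresponding sections $V$ converge weakly in $L^p$ to the section for the limiting data. Indeed, the connections $A_j$ converge uniformly with bounded derivatives, and the forms $b_j$ are bounded in $W^{2,p}$. So every subsequential weak limit solves (\ref{projected}) for the limiting data, with the same bounds.

\section{The balancing condition}

Let $k$ be a large integer. Given a loop $q$ and a small real number $\mu$, we define
\[T=\frac1{2\pi}\int_0^\ell\omega(q)\,dx,\qquad\sigma(x)=\frac1T\int_0^x\omega(q)\,dx,\qquad\varepsilon=\frac{T}{k\sqrt{1+\mu}}.\]
Thus $\sigma\in\R/2\pi\mathbb Z$ is a coordinate on $\gamma$, and $\varepsilon$ is comparable to $1/k$. We take
\[\varphi=\varepsilon\,\omega^{-1/2}\,w(\sigma),\qquad w=w_\zeta+w^\perp,\qquad w_\zeta=\zeta_1e^{ik\sigma}+\zeta_2e^{-ik\sigma}.\]
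Here $\zeta$ lies in the unit sphere $S^3\subset\C^2$, and $w^\perp$ is orthogonal to $e^{\pm ik\sigma}$. Put
\[\|w\|_*=\|w\|_\infty+k^{-1}\|w_\sigma\|_\infty+k^{-2}\|w_{\sigma\sigma}\|_\infty.\]
Let $\mathcal K$ be the set of all $(\xi,w^\perp,\mu)$ such that $\xi$ is $L^2$-orthogonal to $\ker\cJ$ and
\[\|\xi\|_{C^1}\leq k^{-2/5},\qquad\|\xi''\|_\infty\leq K,\qquad\|w^\perp\|_*\leq k^{-1/2},\qquad|\mu|\leq k^{-3/2}.\]
This set is convex, and it is compact in the $C^1$ topology. If $K$ is large, and $k$ is large in terms of $K$, then every point of $\mathcal K\times S^3$ defines glueing data satisfying (\ref{data}).

\begin{proposition}\label{reduced}
For a suitable $K$ and all large $k$, there is a point of $\mathcal K\times S^3$ for which
\[V_1=(d\exp_{q_0})_\xi\,\eta^\sharp(q_0),\qquad V_2=i\kappa\,\varepsilon\,\omega^{3/2}\,w_\zeta,\]
with constants $\kappa\in\R$ and $\eta\in\mathfrak{su}(4)$, $\eta\perp h$.
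\end{proposition}

\begin{proof}
\emph{Step 1: the equation for $\xi$.} Define $f_0$ by
\[-\varepsilon^{-2}(d\exp_{q_0})_\xi^{-1}V_1=\cJ\xi-f_0.\]
The image of the left side of (\ref{balance}) under $(d\exp_{q_0})_\xi^{-1}$ is $\xi''$ plus a smooth function of $(x,\xi,\xi')$. Since $q_0$ is balanced, it equals $\cJ\xi+O(k^{-4/5})$. Moreover,
\[\varepsilon^{-2}\omega|\varphi|^2=|w|^2=1+2\operatorname{Re}(\zeta_1\bar\zeta_2e^{2ik\sigma})+O(k^{-1/2}).\]
Hence (\ref{V1}) gives
\[f_0=(d\exp_{q_0})_\xi^{-1}\Big(\Lambda\varphi'-2\operatorname{Re}(\zeta_1\bar\zeta_2e^{2ik\sigma})\nabla\omega\Big)+O(k^{-1/2}).\]
The first term is bounded by a constant independent of $K$. An integration by parts shows that its $W^{-1,2}$ norm is $O(k^{-1})$.

The operator $\cJ$ is self-adjoint. Let $\hat\xi\perp\ker\cJ$ be the solution of $\cJ\hat\xi-f_0\in\ker\cJ$. The contribution of the first term to $\hat\xi$ is $O(k^{-1})$ in $W^{1,2}$ and bounded in $W^{2,2}$. By interpolation, it is $O(k^{-1/2})$ in $C^1$. Therefore
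\[\|\hat\xi\|_{C^1}\leq Ck^{-1/2},\qquad\|\hat\xi''\|_\infty\leq C_0+Ck^{-1/2},\]
where $C_0$ does not depend on $K$. We fix $K\geq C_0+1$.

\emph{Step 2: the equation for $w$.} Since $\sigma_s=\varepsilon\omega/T$, we have
\[\varphi_{ss}=\varepsilon\,\omega^{3/2}\,\frac{w_{\sigma\sigma}}{k^2(1+\mu)}+\varepsilon\,(\omega^{-1/2})_{ss}\,w,\]
and the last term is $O(\varepsilon^3)$. Define $f$ by
\[-(1+\mu)\,\varepsilon^{-1}\omega^{-3/2}\,V_2=k^{-2}w_{\sigma\sigma}+w+\mu w-f.\]
By (\ref{V2}) we have $f=f_1+f_2$, where $f_1=(1+\mu)\varepsilon\omega^{-3/2}\Gamma$ is $O(k^{-1})$ in $W^{1,\infty}$ and $f_2$ is $O(k^{-9/5})$ in $L^\infty$. Let $\Xi\in\C^2$ consist of the Fourier coefficients of $f$ at the frequencies $\pm k$. Then $|\Xi|\leq Ck^{-9/5}$.

Let $\hat w^\perp$ be the solution, orthogonal to $e^{\pm ik\sigma}$, of
\[k^{-2}\hat w^\perp_{\sigma\sigma}+\hat w^\perp=f-w_\Xi-\mu w^\perp.\]
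For $|j|\neq k$ we have
\[\frac{1+|j|/k}{|1-j^2/k^2|}=\frac k{\big|k-|j|\big|}\leq1+\frac{|j|}{\big|k-|j|\big|}.\]
We apply the Cauchy-Schwarz inequality to the Fourier series, using the last expression for $f_1$ and the middle one for the other terms. The second derivative is then estimated from the equation. This gives
\[\|\hat w^\perp\|_*\leq C\|f_1\|_{W^{1,2}}+Ck\,\|f_2-\mu w^\perp\|_\infty\leq Ck^{-4/5}.\]

\emph{Step 3: a fixed point.} Write $\Xi=c\,\zeta+\Xi^\perp$, where $c\in\C$ and $\Xi^\perp$ is Hermitian orthogonal to $\zeta$. Put
\[\hat\mu=\operatorname{Re}c,\qquad\hat\zeta=\frac{\zeta+\Xi^\perp}{|\zeta+\Xi^\perp|}.\]
By Steps 1 and 2, the map $(\xi,w^\perp,\mu,\zeta)\mapsto(\hat\xi,\hat w^\perp,\hat\mu,\hat\zeta)$ sends $\mathcal K\times S^3$ to itself. By the remarks at the end of Section 6, $f_0$ and $f$ depend continuously on the point in the weak topology of $L^p$. The two solution operators are compact from $L^p$ to $C^1$, so the map is continuous. It is also equivariant under the circle $H/\{\pm1\}$, which acts linearly on $\mathcal K$ and by the Hopf action on $S^3$.

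The quotient of $\mathcal K\times S^3$ is a locally trivial bundle over $\mathbb{CP}^1$ with fibre $\mathcal K$. It is a compact absolute neighborhood retract with the homotopy type of $\mathbb{CP}^1$. The induced map is homotopic to the identity: interpolate linearly in $\mathcal K$, and replace $\Xi^\perp$ by $\tau\Xi^\perp$ for $0\leq\tau\leq1$. Its Lefschetz number is therefore $2$, and it has a fixed point \cite{GD}.

At a representative of this point, $\hat\zeta$ is a multiple of $\zeta$. This forces $\Xi^\perp=0$ and $\hat\zeta=\zeta$, so the representative is itself fixed. There we have $\cJ\xi-f_0\in\ker\cJ$ and
\[k^{-2}w_{\sigma\sigma}+w+\mu w-f=-i\,(\operatorname{Im}c)\,w_\zeta.\]
By non-degeneracy, $\ker\cJ=\{\eta^\sharp(q_0):\eta\perp h\}$, and the proposition follows.
\end{proof}

\begin{proposition}\label{noether}
For large $k$, the data in Proposition \ref{reduced} satisfy $\eta=0$, $\kappa=0$ and $D_\tA^*F_\tA=0$.
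\end{proposition}

\begin{proof}
In this proof, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(M,\varepsilon\,dvol)$. Since $D_\tA^*D_\tA^*F_\tA=0$, equation (\ref{projected}) implies
\begin{equation}\label{test}
(D_\tA U,D_\tA U_1)=(\tilde V,D_\tA U_1)
\end{equation}
for every section $U_1$ of class $W^{1,2}$. We use three test sections.

\emph{The section $U$.} We have
\[\|\rho^{-1}U\|\leq C\|D_\tA U\|.\]
To see this, return to the metric $g$. On $\mathcal O$, the connection form of $\tA$ is $b$, and $|b|_g\to0$. As $\av U=0$, the Poincar\'e inequality bounds $U$ in $L^2(\mathcal O)$ by $D_\tA U$. Now apply to $|U|$ the inequalities of Kato and Poincar\'e on $M$, and Hardy's inequality for the distance to $\gamma$.

On the support of $\chi$, the vertical part of $\tA-B$ is $O(\varepsilon/\rho)$. By (\ref{tilde}) and $D_B^*V=0$, it follows that $|D_\tA^*\tilde V|\leq C\varepsilon\rho^{-1}|V|$ pointwise. Taking $U_1=U$ in (\ref{test}), we obtain
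\begin{equation}\label{DU}
\|D_\tA U\|\leq C\|\rho\,D_\tA^*\tilde V\|\leq C\big(\varepsilon|\eta|+\varepsilon^2|\kappa|\big).
\end{equation}

\emph{The section $\chi_1\eta$.} We have $\|a\|\leq C\varepsilon+C\varepsilon^{\nu-1}\|b\|_X\to0$. Hence $\|D_\tA(\chi_1\eta)\|\leq C|\eta|$. By (\ref{framing}), the projection of $D_B(\chi_1\eta)$ to $Z(T\cC)$ is $-Z(\eta^\sharp)$. Therefore
\[(\tilde V,D_\tA(\chi_1\eta))=-\int_0^\ell|\eta^\sharp(q_0)|^2\,dx+o(|\eta|^2)+O(\varepsilon^2|\kappa||\eta|).\]
For the last term we used that $\Psi$ is coclosed. The integral is at least $c|\eta|^2$, since $\eta\perp h$. Thus (\ref{test}) and (\ref{DU}) give
\[|\eta|+\|D_\tA U\|\leq C\varepsilon^2|\kappa|.\]

\emph{The section $h$.} By (\ref{close}), we have $\|D_\tA h\|=\|[A-A_0+a,h]\|\to0$. So the left side of (\ref{test}) is $o(\varepsilon^2|\kappa|)$, and so is the contribution of $V_1$ to the right side. In the contribution of $V_2$, the term $D_Bh$ drops out up to an exponentially small error, because $\Psi$ is coclosed. The complex structure of $\cN$ is $\frac12\operatorname{ad}h+o(1)$. Hence this contribution is
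\[\int_0^\ell\!\int_{\R^4}\big\langle V_2\Psi,[\varphi\Psi,h]\big\rangle\,dy\,dx+o(\varepsilon^2|\kappa|)
=-2\kappa\varepsilon^2\Big(\int_0^\ell\omega\,|w_\zeta|^2\,dx+o(1)\Big).\]
The last integral equals $2\pi T$, which is bounded below. We conclude that $\kappa=0$. Then $\eta=0$ and $D_\tA U=0$, and (\ref{projected}) is the Yang-Mills equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
For each large $k$ we have found a Yang-Mills connection $\tA$ of class $W^{1,p}$ on the trivial bundle. It is gauge equivalent to a smooth connection $A_k$ \cite[Chapter 9]{We}. A constant rescaling of the metric does not change the equations, so $A_k$ is Yang-Mills for $g$.

The energy measure for $g$ is $\varepsilon$ times the energy measure for $\varepsilon^{-2}g$. In the latter metric,
\[|F_\tA-\chi F_B|\leq C\varepsilon\rho^{-2-\nu},\]
and the right side tends to zero in $L^2(M,\varepsilon\,dvol)$. Each $B_q$ has energy $16\pi^2$. This gives the convergence of the measures. On a compact subset of $M\setminus\gamma$, the weight $\rho$ is comparable to $1/\varepsilon$, and so $|F_{A_k}|_g\leq C\varepsilon^{1+\nu}$.
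\end{proof}

\section{Existence of balanced loops}

We call a pair \emph{concentric} if $v_+=v_-=0$. To find non-degenerate loops, we need to know how $\omega$ depends on the ratio of the scales.

\begin{proposition}\label{beta}
For concentric pairs we have
\[\omega=\frac{\Omega(c)}{\sqrt{\lambda_+\lambda_-}},\qquad c=\frac{\lambda_+^2+\lambda_-^2}{2\lambda_+\lambda_-},\]
and the number $\beta=-\frac{d}{dc}\log\Omega\,\big|_{c=1}$ satisfies $\frac14<\beta\leq\frac38$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to one variable.} We may assume that $u=1$ and $\lambda_+\lambda_-=1$. Let $t=\log|y|$, $z=e^{2t}$ and $\vartheta=\operatorname{Im}(\bar y\,dy)/|y|^2$. In this proof, a prime denotes $d/dt$. After the gauge transformation $y/|y|$ on $E_-$, we have $B=\diag(f_1,f_2)\otimes\vartheta$, where
\[f_1=\frac{\lambda_+^2}{\lambda_+^2+z},\qquad f_2=\frac z{\lambda_-^2+z},\qquad\delta:=f_2-f_1=\frac{\sinh2t}{\cosh2t+c}.\]
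The real eigenform is invariant under the connected group $Spin(4)$. The invariant real off-diagonal perturbations of $B$ are the connections
\[X\otimes\vartheta+\psi J\,dt,\qquad X=\begin{pmatrix}f_1&\phi\\\phi&f_2\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\]
with real functions $\phi(t)$ and $\psi(t)$. Such a connection has energy
\[12\pi^2\int\big(\tr(X'+\psi[J,X])^2+4\tr(X^2-X)^2\big)\,dt.\]
The part which is quadratic in $(\phi,\psi)$ is $24\pi^2I$, and the squared $L^2$ norm of the perturbation is $24\pi^2N$, where
\[I=\int\Big((\phi'-\delta\psi)^2+2\delta'\phi\psi+\frac{\delta''}\delta\phi^2\Big)dt,\qquad N=\int z\Big(\phi^2+\frac{\psi^2}3\Big)dt.\]
Thus $-\omega^2=\min I/N$ depends only on $c$. The minimizer is real analytic. It is $O(e^t)$ as $t\to-\infty$, and it decays exponentially in $|y|$. With $\kappa=\Omega^2/3$, it satisfies
\begin{equation}\label{EL}
p:=\delta\phi'-\delta'\phi-\delta^2\psi=\kappa z\psi,\qquad(z\psi)'=3z\delta\phi.
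\end{equation}
The first equation comes from varying $\psi$. The second says that the eigenform is coclosed.

\emph{Step 2: a formula for $\beta$.} The integrand of $I$ equals
\[\delta^2\big((\phi/\delta)'-\psi\big)^2+\tfrac12\big((\delta^2)'(\phi/\delta)^2\big)',\]
which is linear in $\delta^2$ when $\phi/\delta$ and $\psi$ are held fixed. We differentiate $I/N$ in $c$ in this way. At $c=1$ we have $\delta=\tanh t$, $\delta'=1-\delta^2$ and $\partial_c(\delta^2)=\delta^4-\delta^2$. Hence
\[\partial_cI=\int p^2\,dt-I,\qquad\partial_cN=-\int z\delta'\phi^2\,dt.\]
An integration by parts and (\ref{EL}) give
\[\int p^2\,dt=-\int(p'\delta\phi+2p\delta'\phi+p\delta^2\psi)\,dt=-\kappa\int z\,(3\delta^2\phi^2+2\delta'\phi\psi+\delta^2\psi^2)\,dt.\]
Since $-\partial_c(\Omega^2)N=\partial_cI+\Omega^2\partial_cN$ and $I=-\Omega^2N$, we obtain
\begin{equation}\label{formula}
2\beta=\frac{\int z\,(1-\delta^2)(\psi^2-2\phi\psi)\,dt}{\int z\,(3\phi^2+\psi^2)\,dt}.
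\end{equation}

\emph{Step 3: pointwise bounds.} From now on $c=1$. We also use $\delta\in(-1,1)$ as a variable, so that $z=(1+\delta)/(1-\delta)$. Let
\[\psi_0=z^{-1}\cosh^{-3}t,\qquad m=(1-\delta)^3(1+\delta).\]
Then $\psi_0'=-(2+3\delta)\psi_0$ and $z\psi_0^2\,dt=m\,d\delta$. The test pair $\psi=-\phi=\psi_0$ has
\[I=\int_{-1}^18\delta(1-\delta)\,m\,d\delta=-\frac{256}{35},\qquad N=\frac{32}{15}.\]
Therefore $\kappa\geq\frac87>1$.

For $t\neq0$, equations (\ref{EL}) imply
\[\Big(\frac{p'}{z\delta^2}\Big)'=3\Big(\frac1z+\frac\kappa{\delta^2}\Big)p.\]
If $p$ had a zero, it would vanish on a half-line by the maximum principle, and then everywhere by analyticity. So we may assume that $\psi>0$. Write $\psi=f\psi_0$ and $\phi=-(1+r)\psi$. In terms of the operator $\cD r=-\delta r'+(1+2\delta+5\delta^2)r$, equations (\ref{EL}) become
\begin{equation}\label{riccati}
f'=-3\delta rf,\qquad\cD r+3\delta^2r^2=z(\kappa-1+\delta^2).
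\end{equation}
Put $n=(1-\delta^2)m/\delta$. Every smooth function $e$ satisfies
\[\frac d{d\delta}(ne)=-\frac m{\delta^2}\,\cD e.\]
Integrating from both ends, we get a comparison principle: if $\cD e\geq0$ and $ne\to0$ as $\delta\to\pm1$, then $e\geq0$.

The function $fr$ is bounded, and $\cD(fr)=z(\kappa-1+\delta^2)f\geq0$. Hence $r\geq0$. We also have $r\leq1+z$ for large $|t|$, since otherwise the solution of the Riccati equation in (\ref{riccati}) would blow up at a finite value of $t$. So $e=z/5-r$ satisfies $ne\to0$ at both ends. Since $\cD z=z(1+5\delta^2)$, we have
\[\cD e=(\tfrac65-\kappa)z+3\delta^2r^2.\]
The function
\[ne+(\tfrac65-\kappa)\big(\tfrac13\delta^3-2\delta-\delta^{-1}\big)\]
has derivative $-3mr^2$ with respect to $\delta$. So it has no pole at $0$, and it is non-increasing. Its values at $\delta=\mp1$ are $\pm\frac83(\frac65-\kappa)$. Thus $\kappa\leq\frac65$, and the comparison principle gives
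\[0\leq r\leq z/5.\]

\emph{Step 4: conclusion.} Formula (\ref{formula}) now reads
\[2\beta=\frac{\int(1-\delta^2)(3+2r)\,f^2m\,d\delta}{\int(4+6r+3r^2)\,f^2m\,d\delta}.\]
As $r\geq0$, we have $2\beta\leq\frac34$. Twice the numerator minus the denominator is at least $\int\Theta f^2m\,d\delta$, where
\[\Theta=2-6\delta^2-\tfrac15(2+4\delta^2)z-\tfrac3{25}z^2.\]
The function $z$ is positive and convex in $\delta$, and $\delta\,dz/d\delta\geq-\frac12$. Hence $d^2\Theta/d\delta^2\leq-12+\frac85<0$. Furthermore, $\Theta(0)>0$ and
\[\int_0^1\Theta m\,d\delta=\frac{16}{35}-\frac{48}{175}-\frac{39}{250}>0,\qquad
\int_{-1}^0\Theta m\,d\delta=\frac{16}{35}-\frac{48}{175}-\frac9{250}>0.\]
It follows that $\Theta m$ has positive integral over every interval containing $0$. By (\ref{riccati}), the superlevel sets of $f^2$ are such intervals. Therefore $\int\Theta f^2m\,d\delta>0$, which means that $\beta>\frac14$.
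\end{proof}

The reflection $y\mapsto-y$ induces the isometry $v_\pm\mapsto-v_\pm$ of $\cC$. It preserves $P_x$ and $\omega$, and its fixed points are the concentric pairs. So a critical point of the action among concentric loops is balanced, and its operator $\cJ$ splits into a concentric part and a part acting on $(v_+,v_-)$. We call the loop \emph{concentrically non-degenerate} if the kernel of the first part is the tangent space of the $G$-orbit. The action of concentric loops involves the metric only through $\ell$, the connection on $N\gamma$, and
\[W=\tfrac14\Ric(\gamma',\gamma').\]

Both kinds of non-degenerate loops in $\cC^0$ persist under small changes of $\ell$, of the connection and of $R_x$. To see this, restrict the action to the $H$-invariant slice $\exp_{q_0}((\ker\cJ)^\perp)$, taken among concentric loops in the concentric case. The implicit function theorem gives a unique nearby critical point. It is fixed by $H$, so it lies in $\cC^0$. It is balanced by $G$-invariance, and the dimension of the kernel cannot increase.

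\begin{lemma}\label{constant}
Suppose that $N\gamma$ has trivial holonomy and that $W$ is a positive constant. Then the constant concentric loop with $u=1$ and $\lambda_\pm=\lambda$, where $16\pi^2W\lambda^3=\Omega(1)$, is balanced. It is concentrically non-degenerate provided that
\begin{equation}\label{nonres}
3W,\ (2-4\beta)W\notin\{(2\pi j/\ell)^2:j\in\mathbb Z\}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda_\pm=\lambda+\lambda_1\pm\lambda_2$. Up to terms of third order,
\[\omega=\frac{\Omega(1)}\lambda\Big(1-\frac{\lambda_1}\lambda+\frac{\lambda_1^2}{\lambda^2}+\big(\tfrac12-2\beta\big)\frac{\lambda_2^2}{\lambda^2}\Big).\]
Since $P_x=4\pi^2W(\lambda_+^2+\lambda_-^2)$, we find to the same order
\[P_x+\omega=\text{const}+8\pi^2W\big(3\lambda_1^2+(2-4\beta)\lambda_2^2\big).\]
The metric in these directions is $16\pi^2(d\lambda_1^2+d\lambda_2^2)$. They are orthogonal to the $G$-orbit, by Lemma \ref{metric} and $H$-invariance. So $\cJ$ acts on $\lambda_1$ as $\partial_x^2+3W$, on $\lambda_2$ as $\partial_x^2+(2-4\beta)W$, and on the tangent space of the orbit as $\partial_x^2$.
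\end{proof}

\begin{lemma}\label{centres}
Let $q_0$ be a concentrically non-degenerate balanced loop in $\cC^0$. There are arbitrarily $C^\infty$-small changes of $g$, supported near $\gamma$, after which $\gamma$ is a non-degenerate closed geodesic and $q_0$ is a non-degenerate balanced loop.
\end{lemma}

\begin{proof}
Let $S$ be a trace-free symmetric form on $N\gamma$. Subtract $S(y,y)\,dx^2$, multiplied by a cut-off function, from $g$. This replaces $R_x$ by $R_x+S$ and does not affect the concentric problem. By Lemma \ref{metric} and $SO(4)$-invariance, the other part of $\cJ$ is the operator
\[\nabla_x^2+(R_x+S)\otimes1+1\otimes\mathcal H(x)\qquad\text{on }N\gamma\otimes\R^2,\]
where $\mathcal H(x)$ is a symmetric matrix which does not depend on $S$.

The holonomy lies in $SO(4)$, so $N\gamma$ is the sum of two parallel plane bundles. Choose $S_0$ so that $R_x+S_0$ equals $W+\tau$ on one of them and $W-\tau$ on the other. The operator is then invertible for all $\tau$ outside a discrete set. Fix such a $\tau$. By the analytic Fredholm theorem, the operator is invertible for $S=\tau_1S_0$ and all small $\tau_1\neq0$.

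Finally, $\omega$ is translation invariant. So a periodic normal Jacobi field of $\gamma$ would give an element of the kernel with $v_+=v_-$, and $\gamma$ is non-degenerate.
\end{proof}

A non-degenerate simple closed geodesic persists under $C^2$-small changes of the metric, and its length, normal connection and curvature $R_x$ vary continuously. So the conclusion of Lemma \ref{centres} is a $C^2$-open condition.

\begin{proof}[Proof of Theorem \ref{sphere}]
A great circle has $\ell=2\pi$, $W=1$ and trivial holonomy. By Proposition \ref{beta}, we have $\frac12\leq2-4\beta<1$. Hence (\ref{nonres}) holds. If $g$ is sufficiently $C^2$-close to the round metric, then every closed geodesic of length less than $3\pi$ is close to a great circle. It is therefore simple, and it carries a concentrically non-degenerate balanced loop in $\cC^0$.

For a $C^\infty$-dense set of such metrics, these geodesics are non-degenerate \cite{An}, hence finite in number, and pairwise disjoint \cite{Ra}. Sufficiently $C^2$-small perturbations then create no new ones. We apply Lemma \ref{centres} to each of them. It follows that the metrics for which all these geodesics are non-degenerate and carry non-degenerate balanced loops in $\cC^0$ form a $C^2$-open and $C^\infty$-dense subset. Theorem \ref{glue} completes the proof.
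\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
By Theorem \ref{glue} and Lemma \ref{centres}, it suffices to approximate a given metric in $C^1$ by metrics which have a simple closed geodesic with a concentrically non-degenerate balanced loop in $\cC^0$.

Every metric on $M$ has a closed geodesic \cite{Kl}. By \cite{Ra}, we may assume after a small perturbation that there is a simple one, $\gamma$. Choose a periodic orthonormal frame of $N\gamma$ in which the connection form is $\theta\,dx$ with a constant $\theta\in\mathfrak{so}(4)$. It acts on $\lambda_\pm u_\pm$ by right multiplication with imaginary quaternions $\theta_\pm$.

Consider the concentric problem for the connection $\tau\theta\,dx$, where $0\leq\tau\leq1$, and for a constant $W$. By Lemma \ref{metric}, a loop with $u=1$ which is constant in our frame is balanced if $(\lambda_+,\lambda_-)$ is a critical point of
\[4\pi^2\sum_\pm\big(W-\tau^2|\theta_\pm|^2\big)\lambda_\pm^2+\omega.\]
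For $\tau=0$ there is a non-degenerate critical point, by the proof of Lemma \ref{constant} and the inequality $\beta<\frac12$. After rescaling $\lambda_\pm$ by $W^{1/3}$, the problem depends only on $\tau^2|\theta_\pm|^2/W$. So for large $W$ this critical point continues to all $\tau\in[0,1]$. We fix such a $W$ which also satisfies (\ref{nonres}).

The function $\omega$ and the metric on the concentric pairs are real analytic in $\lambda_\pm$. Indeed, they are obtained from an isolated eigenvalue of $\LL_B$ and from the inverse of $D_B^*D_B$, and these operators are analytic in $\lambda_\pm$. Hence the concentric part of $\cJ$ is an analytic family of Fredholm operators in $\tau$. Its kernel has the least possible dimension, $14$, at $\tau=0$. The same then holds for all but finitely many $\tau\in[0,1]$.

It remains to realize these data. In Fermi coordinates for our frame, add to $g$ the tensor $(R_x(y,y)-W|y|^2)\,dx^2$, cut off at distance $r$ from $\gamma$. This change is $O(r)$ in $C^1$, and it makes $R_x=W\,\mathrm{Id}$. Then add
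\[|dy+\tau\theta y\,dx|^2-|dy+\theta y\,dx|^2,\]
with the same cut-off, for a non-exceptional $\tau$ so close to $1$ that this change is also small. For the new metric, $\gamma$ is a geodesic of length $\ell$ with normal connection $\tau\theta\,dx$ and $R_x=W\,\mathrm{Id}$. It therefore carries the required loop.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} D. V. Anosov, \textit{On generic properties of closed geodesics,} Math. USSR Izv. 21, 1--29 (1983)

\bibitem{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer, \textit{Self-duality in four-dimensional Riemannian geometry,} Proc. Roy. Soc. London A 362, 425--461 (1978)

\bibitem{Ba} M. Badran, \textit{Nonabelian Higgs fields from minimal submanifolds,} arXiv:2610.35837 (2026)

\bibitem{BL} J.-P. Bourguignon and H. B. Lawson, \textit{Stability and isolation phenomena for Yang-Mills fields,} Comm. Math. Phys. 79, 189--230 (1981)

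\bibitem{Br} S. Brendle, \textit{On the construction of solutions to the Yang-Mills equations in higher dimensions,} arXiv:math/0302093 (2003)

\bibitem{DPV} J. D\'avila, A. Pistoia and G. Vaira, \textit{Bubbling solutions for supercritical problems on manifolds,} arXiv:1403.2513 (2014)

\bibitem{DP} G. De Philippis and A. Pigati, \textit{Non-degenerate minimal submanifolds as energy concentration sets: a variational approach,} Comm. Pure Appl. Math. 77 (2024)

\bibitem{GD} A. Granas and J. Dugundji, \textit{Fixed Point Theory,} Springer (2003)

\bibitem{Kl} W. Klingenberg, \textit{Lectures on Closed Geodesics,} Springer (1978)

\bibitem{Ma} S. Ma, \textit{Constant mean curvature surfaces of Delaunay type along a closed geodesic,} arXiv:1412.4240 (2014)

\bibitem{MP} R. Mazzeo and F. Pacard, \textit{Foliations by constant mean curvature tubes,} Comm. Anal. Geom. 13 (2005)

\bibitem{PR} F. Pacard and M. Ritor\'e, \textit{From constant mean curvature hypersurfaces to the gradient theory of phase transitions,} J. Diff. Geom. 64, 359--423 (2003)

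\bibitem{Ra} H.-B. Rademacher, \textit{Simple closed geodesics in dimensions $\geq3$,} arXiv:2208.03044 (2022)

\bibitem{RU} H. Rubin and P. Ungar, \textit{Motion under a strong constraining force,} Comm. Pure Appl. Math. 10 (1957)

\bibitem{Ta} F. Takens, \textit{Motion under the influence of a strong constraining force,} in Global Theory of Dynamical Systems, Lecture Notes in Math. 819, Springer (1980)

\bibitem{Ti} G. Tian, \textit{Gauge theory and calibrated geometry, I,} Ann. of Math. 151, 193--268 (2000)

\bibitem{Wa1} T. Walpuski, \textit{$G_2$-instantons, associative submanifolds and Fueter sections,} Comm. Anal. Geom. 25 (2017)

\bibitem{Wa2} T. Walpuski, \textit{$Spin(7)$-instantons, Cayley submanifolds and Fueter sections,} Comm. Math. Phys. 352, 1--36 (2017)

\bibitem{We} K. Wehrheim, \textit{Uhlenbeck Compactness,} European Mathematical Society (2004)

\end{thebibliography}
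\end{document}
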